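\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\hA}{\widehat{\mathcal A}}
\newcommand{\hB}{\widehat{\mathcal B}}
\newcommand{\M}{\mathcal M}
\newcommand{\Ob}{\mathcal O}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title[The Zener drag law]{Mean curvature flow through a field of small obstacles: the Zener drag law}
\author{Claude}
\date{Autonomous unpublished manuscript}

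\subjclass[2020]{53E10, 35B27, 35R35, 35R60}

\begin{abstract}
We study mean curvature flow in $\R^3$ among randomly placed particles of size $\eps$ whose number density is of order $1/(\eps^2|\log\eps|)$. The particles are star-shaped obstacles on either side of the surface, or spheres that the surface meets at a prescribed angle. For arbitrary initial data, and through all singularities, weak solutions converge almost surely to a level set flow by mean curvature with dry friction. The friction is determined by minimal surfaces with one catenoidal end. For spheres it is explicit, and we obtain the Smith--Zener law of metallurgy with its logarithmic correction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A surface that moves by mean curvature through a cloud of tiny particles is caught by each of them for a while before it tears itself free. We ask which law of motion is visible on the large scale.

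Let the surface separate two phases $A$ and $B$ in $\R^3$. We write $\nu$ for the outer normal of $A$, $H$ for the mean curvature, which is positive if $A$ is a ball, and $V$ for the inward normal velocity. The small scale rules are the following.
\begin{enumerate}
\item Away from the particles, $V=H$.
\item Particles that are \emph{inner obstacles} have to stay in $A$, and \emph{outer obstacles} have to stay in $B$.
\item Particles that are \emph{inclusions} belong to neither phase, and the surface meets them at a prescribed angle.
\end{enumerate}

For fixed obstacles, solutions were constructed by time discretisation by L.~Almeida, A.~Chambolle and M.~Novaga \cite{ACN} and by E.~Spadaro \cite{Spa}. M.~Rupflin and O.~Schn\"urer \cite{RS} obtained global solutions from complete graphs of optimal regularity in one dimension higher. G.~Mercier and M.~Novaga \cite{MN,Mer} developed the classical and the level set theory, and K.~Takasao and T.~Laux \cite{Tak,LT} treated Brakke flows and BV solutions. These works describe a given configuration of obstacles. They leave open what many small obstacles do collectively.

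In metallurgy that question goes back to C.~Zener, as reported by C.~S.~Smith \cite{Smi} in 1948. The accepted answer is that the particles exert a constant pressure against the motion, so that surfaces of small curvature do not move at all. M.~Ashby, J.~Harper and J.~Lewis \cite{AHL} computed how the force of one sphere depends on the contact angle. P.~Hellman and M.~Hillert \cite{HH} took the catenoidal dimple around each particle into account and predicted a logarithmic correction to the pressure. These arguments are heuristic.

The rigorous results on random obstacles that we know concern interfaces driven by an external force. N.~Dirr, P.~Dondl and M.~Scheutzow \cite{DDS} proved pinning for small forces, as a step towards deriving a friction law from viscous motion. L.~Courte, P.~Dondl and M.~Ortiz \cite{CDO} found the scaling of the critical force for curves. S.~Armstrong and P.~Cardaliaguet \cite{AC}, and recently J.~Fischer and J.~Ingmanns \cite{FI1,FI2}, proved homogenisation to first order equations, in which curvature no longer appears. For the Bernoulli problem, W.~Feldman and I.~Kim \cite{FK} related static pinning by dilute defects to the effect of a single defect.

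Here we derive the law of motion itself. If the particles have size $\eps$ and number density of order $1/(\eps^2|\log\eps|)$, then the flow converges as $\eps\to0$ to the solution of
\begin{equation}\label{law}
V=\Phi(\nu,H):=
\begin{cases}
H-\kappa_+(\nu)&\text{if }H>\kappa_+(\nu),\\
0&\text{if }-\kappa_-(-\nu)\le H\le\kappa_+(\nu),\\
H+\kappa_-(-\nu)&\text{if }H<-\kappa_-(-\nu).
\end{cases}
\end{equation}
Thus mobility and surface tension are unchanged, and the particles turn into dry friction. We identify $\kappa_\pm$ in terms of minimal surfaces. No regularity is assumed of the initial data or of any of the flows. This matters, because the surface has to change its topology in order to leave an obstacle behind.

The basic idea is to combine logarithmic dimples, one for each particle, into a single graphical barrier. The singularities are never resolved. They enter only through a compactness argument for one particle, which shows that a surface pulling hard enough must come off.

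\section{Definition of a solution}

\begin{definition}[The medium]\label{def:medium}
A \emph{particle} is a compact set $K$ in the open unit ball $B_1\subset\R^3$ which is labelled in one of three ways.
\begin{enumerate}[(i)]
\item It is an \emph{inner obstacle} or an \emph{outer obstacle}. In these cases we ask that $K\neq\emptyset$ and $\theta K\subset\interior K$ for $0\le\theta<1$.
\item It is an \emph{inclusion}. Then $K=\overline B_\varrho$ with $\varrho\in(0,1)$, and a number $\sigma\in(-1,1)$ is given.
\end{enumerate}
Fix particles $K_1,\dots,K_J$, numbers $\lambda_1,\dots,\lambda_J>0$ and $\beta\in(\frac23,1)$. For small $\eps>0$ put
\[\Lambda=\log(1/\eps).\]
Take independent Poisson processes in $\R^3$ with intensities $\lambda_j/(\eps^2\Lambda)$, and delete every point that has another point, of any type, within distance $\eps^\beta$. At each remaining point $X_i$, of type $j(i)$, we place the particle $X_i+\eps K_{j(i)}$.
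\end{definition}

The deletion keeps the particles apart. It affects a fraction $O(\eps^{3\beta-2})$ of the points.

For a smooth function $\ph$ let $\Delta_T\ph$ be the trace of $D^2\ph$ over the plane $(\nabla\ph)^\perp$. Where $\nabla\ph=0$ we take the least trace over all planes, so that $\Delta_T\ph$ is lower semicontinuous. We say that $\ph(X,t)$ \emph{touches} a closed set $\A\subset\R^3\times[0,\infty)$ at $(X_0,t_0)\in\A$, $t_0>0$, if the restriction of $\ph$ to $\A\cap\{t\le t_0\}$ has a local maximum there.

\begin{definition}[Weak solution]\label{def:sol}
A closed set $\A\subset\R^3\times[0,\infty)$ is a \emph{subsolution} if it avoids the interiors of the outer obstacles and of the inclusions, and if, whenever $\ph$ touches $\A$ at $(X,t)$, one of the following holds at that point.
\begin{enumerate}[(a)]
\item $\ph_t\ge\Delta_T\ph$.
\item $X$ lies in an inner obstacle.
\item $X$ lies on the boundary of an inclusion with outer unit normal $n$, and $\nabla\ph\cdot n\le\sigma|\nabla\ph|$.
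\end{enumerate}
We write $\A_t$ for the time slices and
\[\hA:=\A\setminus\bigcup_iB_\eps(X_i)\times[0,\infty).\]
The \emph{dual medium} is obtained by exchanging inner and outer obstacles and replacing each $\sigma$ by $-\sigma$.

Let $u_0\in C(\R^3)$ be constant outside a ball. A \emph{weak solution} with initial datum $u_0$ consists of a subsolution $\A$ and a subsolution $\B$ for the dual medium, which together cover space-time outside the inclusions and satisfy $\hA_0\subset\{u_0\ge0\}$ and $\hB_0\subset\{u_0\le0\}$.
\end{definition}

This is the usual viscosity formulation, written for sets, and (c) is the weak form of the angle condition $\nu\cdot n=\sigma$. Passing to the closed set $\hA$ discards the small drops that remain around inner obstacles.

\begin{remark}
The sets $\{u\ge0\}$ and $\{u\le0\}$ of a level set solution form a weak solution, see \cite{Mer} for obstacles and \cite{GS,IS} for angle conditions. In general, Perron's method \cite{CIL} gives a weak solution in the standard way. One takes for $\A$ the largest subsolution that starts in the union of $\{u_0\ge0\}$ and the particles, and for $\B$ the closure of the complement of $\A$ and the inclusions. Weak solutions need not be unique. Our results apply to all of them.
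\end{remark}

\section{Main results and overview of the proof}

Given a unit vector $\nu$ we write $X=(x,z)$ with $z=X\cdot\nu$ and $x\in\nu^\perp$.

\begin{definition}[Strength of a particle]\label{def:strength}
Let $K$ be compact. A \emph{holding set of growth} $a>0$ for $(K,\nu)$ is a closed set $F\supset K$ with the following properties. Outside $K$, it is a smooth domain with minimal boundary. Outside a compact set, it agrees with a subgraph $\{z\le v(x)\}$, where
\[v(x)=-a\log|x|+O(1)\quad\text{as }|x|\to\infty.\]
Let $c(K,\nu)$ be the supremum of the growths of all holding sets. The \emph{strengths} of a particle are
\[
\big(c^+(\nu),c^-(\nu)\big)=
\begin{cases}
\big(c(K,\nu),\,0\big)&\text{for an inner obstacle},\\
\big(0,\,c(K,\nu)\big)&\text{for an outer obstacle},\\
\big(\varrho\frac{1+\sigma}2,\,\varrho\frac{1-\sigma}2\big)&\text{for an inclusion}.
\end{cases}
\]
Denoting by $c_j^\pm$ the strengths of $K_j$, we set
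\begin{equation}\label{kappa}
\kappa_\pm(\nu):=\frac\pi2\sum_{j=1}^J\lambda_j\,c_j^\pm(\nu)^2 .
\end{equation}
\end{definition}

The functions $\kappa_\pm$ are continuous by Corollary \ref{cor:c}. The level set form of \eqref{law},
\begin{equation}\label{limit}
u_t+|\nabla u|\,\Phi\Big(-\frac{\nabla u}{|\nabla u|},-\frac{\Delta_Tu}{|\nabla u|}\Big)=0,\qquad u(\cdot,0)=u_0,
\end{equation}
is therefore a geometric degenerate parabolic equation. It has a unique bounded continuous viscosity solution and satisfies the comparison principle \cite{CGG,GGIS}.

From now on $\eps$ runs through a fixed sequence $\eps_k$ with $\sum\eps_k<\infty$. The media for different $k$ may be coupled in any way.

\begin{theorem}\label{thm1}
Almost surely, the following holds for every $u_0$ and all weak solutions $(\A^\eps,\B^\eps)$ with initial datum $u_0$. Let $u$ solve \eqref{limit}, with $\Phi$ given by \eqref{law} and \eqref{kappa}. Then each compact subset of $\{u<0\}\subset\R^3\times[0,\infty)$ is disjoint from $\hA^\eps$ for small $\eps$, and each compact subset of $\{u>0\}$ is disjoint from $\hB^\eps$ for small $\eps$.

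In particular, $\A^\eps_t\to\{u(\cdot,t)>0\}$ in $L^1_{\rm loc}$ at every time $t$ at which $\{u(\cdot,t)=0\}$ has measure zero.
\end{theorem}

A surface whose curvature is below the threshold also does not creep on longer time scales.

\begin{theorem}\label{thm2}
Almost surely, the following holds for every $u_0$ and all weak solutions with this initial datum. Let $\Omega\supset\{u_0\ge0\}$ be an open set with smooth compact boundary on which $H>-\kappa_-(-\nu)$. Then for small $\eps$,
\[\hA^\eps_t\subset\Omega\quad\text{for all }t\in[0,\infty).\]
The same is true with $\hB^\eps$, $\{u_0\le0\}$ and $\kappa_+$ in place of $\hA^\eps$, $\{u_0\ge0\}$ and $\kappa_-$.
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item The shape of an obstacle enters only through $c(K,\nu)$. For a ball, this number is the radius.
\item We treat two phases and separated particles in three dimensions. We do not obtain a rate of convergence.
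\end{enumerate}
\end{remark}

Let us explain where \eqref{kappa} comes from. An attached particle creates a dimple of the form $-\eps\alpha\log|x|$ and exerts the force $2\pi\eps\alpha$. The other particles screen the dimple at distances of order $\sqrt{\eps\Lambda}$. Its depth is thus about $\eps\alpha\Lambda/2$. The surface comes off when $\alpha$ reaches the strength $c$. Summing over the heights $\eps\Lambda\zeta$ of the attached particles gives the pressure
\[\frac{\lambda}{\eps^2\Lambda}\cdot2\pi\eps\cdot\eps\Lambda\int_0^{c/2}2\zeta\,d\zeta=\frac\pi2\lambda c^2 .\]
Computations of this kind are classical in physics \cite{HH,JdG}, and the logarithmic correctors are related to those of D.~Cioranescu and F.~Murat \cite{CM}.

There are two difficulties in making this rigorous. The first is to show that a weak solution stays attached below the threshold $c$ and comes off above the same threshold. We do this in Section \ref{sec:single}. The second is that a screening cell contains only about $\Lambda$ particles. Some cells therefore deviate from the mean by a fixed factor, and a test function will tend to touch the surface in just those cells. In Section \ref{sec:random} we show that in a box of horizontal side length of order $L\sqrt{\eps\Lambda}$ the deviation is due to at most $C\Lambda$ points, with $C$ independent of $L$. In Section \ref{sec:barrier} we use this to build a perturbed test function in the sense of L.~C.~Evans \cite{Eva}. The exceptional points cost a height $C\log L$, whereas strict touching gains a height of order $L^2$. The theorems follow in Section \ref{sec:proofs}.

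\section{Notation and elementary properties of subsolutions}

Being a subsolution is a local property, and we also use it on subsets of space-time and for a single particle of unit size. Upper limits of sequences of subsolutions for the same medium are subsolutions, and so are closures of unions. Indeed, one makes the maximum strict and approximates the touching point, and the alternative (a)--(c) passes to the limit.

A closed set $S\subset\R^3$ is called \emph{stationary} if it avoids the interiors of outer obstacles and inclusions, and if (a), (b) or (c) holds whenever a time-independent function has a local maximum on $S$.

For $\ph=z-v(x,t)$, condition (a) reads $v_t\le\M v$, where
\[\M v=\Delta v-\frac{D^2v(Dv,Dv)}{1+|Dv|^2},\qquad|\M v-\Delta v|\le|Dv|^2|D^2v|.\]
We write $Z_R=\{|x|\le R,\ |z|\le R\}$.

\begin{lemma}\label{lem:elem}
Let $\A$ be a subsolution and let $\eps$ be small.
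\begin{enumerate}[(i)]
\item Each $(X,t)\in\A$ with $t>0$ and $X$ outside the inner obstacles is a limit of points of $\A$ with earlier times.
\item Each $(X,t)\in\hA$ with $t>0$ is a limit of points of $\hA$ with earlier times.
\item If the particle at $X_i$ is not an inner obstacle and $\A$ misses $\partial B_\eps(X_i)$ during $[t-\eps^2,t]$, then $\A_t\cap B_\eps(X_i)=\emptyset$.
\item For $s\le t$, each point of $\hA_t$ lies within distance $C(\eps^\beta+\eps^{-\beta}(t-s))$ of $\hA_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose not. Let $e$ be a unit vector, with $e=n(X)$ if $X$ lies on an inclusion. For large $k$, the function $e\cdot Y-k|Y-X|^2$ has a maximum on $\A_t$ at a point $Y_k$ close to $X$. There are no earlier points nearby, so $\ph(Y,s)=e\cdot Y-k|Y-X|^2-5ks$ touches $\A$ at $(Y_k,t)$. Both (a) and (b) fail. If $Y_k$ lies on an inclusion, then so does $X$, and convexity gives $Y_k=X$ and $\nabla\ph=n$. Hence (c) fails too.

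(ii) By (i) we may assume $X\in\partial B_\eps(X_i)$. If the claim is false, then (i) shows that near $(X,t)$ and up to time $t$ the set $\A$ lies in $\overline B_\eps(X_i)$. So $|Y-X_i|^2$ touches $\A$ outside the particles, contradicting (a).

(iii) Otherwise $|Y-X_i|^2+3s$ attains its maximum over $\A\cap(\overline B_\eps(X_i)\times[t-\eps^2,t])$ in the open ball and after the initial time. There (a), (b) and (c) all fail.

(iv) Let $X\in\hA_t$. As the particles are $\eps^\beta$-separated, there is $\rho\in\{\eps^\beta/4,\eps^\beta/16\}$ such that the shell $\rho/2\le|Y-X|\le\rho$ meets none of the balls $\overline B_\eps(X_i)$. Suppose that $t-s\le\rho^2/8$ and $\hA_s\cap\overline B_\rho(X)=\emptyset$. Consider the first time $s'>s$ at which $\hA$ meets $\{|Y-X|^2+5(s'-s)\le\rho^2\}$. By (ii) the contact occurs on the boundary of this ball, hence in the shell. There $-|Y-X|^2-5s'$ touches $\A$, contradicting (a). The claim follows by iteration.
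\end{proof}

\section{A single particle: release and holding}\label{sec:single}

In this section there is only one particle $K\subset B_1$.

\begin{lemma}\label{lem:slide}
Let $K$ be an outer obstacle, an inclusion, or the inner obstacle $\overline B_\varrho$, and accordingly let $c=0$, $c=\varrho\frac{1+\sigma}2$, or $c=\varrho$. Suppose that $S$ is stationary and
\[S\subset\{z\le m-a'\log(1+|x|)\}\]
for some $m\in\R$ and $a'>c$. Then $|x|$ is bounded on $S$, and $S\cap\partial B_1=\emptyset$.
\end{lemma}

\begin{proof}
Fix $a\in(c,a')$ and $\mu\in(a/a',1)$, and consider
\[\ph_h=|x|-a\cosh\big(\mu(z-h)/a\big),\qquad h\in\R.\]
The mean curvature of a surface $|x|=\rho(z)$ has the sign of $1+\rho'^2-\rho\rho''$. Here this equals $1-\mu^2$, so $\Delta_T\ph_h>0$ on $\{\ph_h=0\}$.

If $K$ is the inner obstacle $\overline B_\varrho$, these surfaces miss $K$. Let $K$ be an inclusion. For $\mu=1$, the normal $N=\nabla\ph_h/|\nabla\ph_h|$ at a point $X\in\partial K\cap\{\ph_h=0\}$ satisfies
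\begin{equation}\label{angle}
N\cdot X=a-z\tanh\frac{z-h}a\ \ge\ a-\sqrt{(\varrho^2-|x|^2)(1-a^2/|x|^2)}\ \ge\ 2a-\varrho .
\end{equation}
Thus $N\cdot n\ge2a/\varrho-1>\sigma$. The inequality $N\cdot n>\sigma$ persists for all $h$ if $\mu$ is close to $1$.

In all three cases, then, $\ph_h$ cannot attain the maximum value $0$ on $S$. Since $\mu/a>1/a'$, we have $\ph_h<0$ on $S$ for large $h$. For $h$ in a bounded interval the same holds outside a fixed compact set. Lowering $h$, we find $\ph_h<0$ on $S$ for all $h$, that is, $S\subset\{|x|<a\}$.

Choose a smooth $\chi\ge0$ that vanishes on $[-1,1]$ and satisfies $\chi''\le3$ and $\chi(z)-z^2\to\infty$ as $|z|\to\infty$. If $S$ met $\partial B_1$, then $\ph=|X|^2-\chi(z)$ would attain its maximum on $S$ at a point with $|X|\ge1$. This contradicts (a), because $\Delta_T\ph\ge1$.
\end{proof}

\begin{corollary}\label{cor:c}
The number $c(K,\nu)$ is monotone in $K$, and we have $c(\theta K,\nu)=\theta c(K,\nu)$ and $c(\overline B_\varrho,\nu)=\varrho$. For an obstacle as in Definition \ref{def:medium}, $c(K,\cdot)$ is continuous with values in $(0,1)$.
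\end{corollary}

\begin{proof}
If $F$ is a holding set for $K\subset K'$, then $F\cup K'$ is one for $K'$. Homogeneity is clear. The set $\overline B_\varrho\cup\{z\le0,\ |x|\le\varrho\cosh(z/\varrho)\}$ has growth $\varrho$. Holding sets are stationary for the inner obstacle $K$, so Lemma \ref{lem:slide} excludes larger growths. Finally, let $\theta<1$. For rotations $Q$ close to the identity we have $\theta K\subset Q^{-1}K\subset\theta^{-1}K$, and $c(K,Q\nu)=c(Q^{-1}K,\nu)$.
\end{proof}

\begin{lemma}[Release]\label{lem:release}
Let $K$ be any particle and $a>c^+(\nu)$. There is $R_0$ such that the following holds for $R\ge R_0$, in coordinates $(x,z)$ adapted to any unit vector $\nu'$ with $|\nu'-\nu|\le1/R_0$.

Let $\A$ be a subsolution near $Z_R\times[-R^3,0]$. Suppose that its points in this set satisfy $z\le\log R$, and that those with $|x|=R$ satisfy $z\le-a\log R$. Then $\A_0\cap\partial B_1=\emptyset$.
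\end{lemma}

\begin{proof}
\emph{Step 1: a barrier.} Fix $a'\in(c^+(\nu),a)$ and put
\[f(x)=m-a'\log(\ell+w),\qquad w=\sqrt{\ell^2+|x|^2}.\]
Here $\ell\ge1$ is large depending on $a'$, and $m$ is such that $f\ge2$ for $|x|\le1$. Then $\Delta f=-a'\ell w^{-3}$, $|Df|\le Cw^{-1}$ and $|D^2f|\le Cw^{-2}$, so $\M f<0$. For $|x|\le R$ let
\[v=f+\vartheta(t)\Big(2-\frac{|x|^2}{R^2}\Big),\qquad\vartheta(t)=(a+1)\,e^{-(t+R^3)/R^2}\log R .\]
We have $v_t-\Delta v\ge a'\ell w^{-3}+2\vartheta R^{-2}$. From $|Dv|\le C(w^{-1}+\vartheta|x|R^{-2})$ and $|D^2v|\le C(w^{-2}+\vartheta R^{-2})$ we get
\[|Dv|^2|D^2v|\le C\big(w^{-4}+\vartheta\ell^{-2}R^{-2}+(\vartheta^2+\vartheta^3)R^{-4}\big).\]
Hence $v_t>\M v$ if $\ell$ and then $R$ are large. Moreover $z<v$ at the points of $\A$ with $t=-R^3$ or $|x|=R$, and $\{z\ge v\}$ misses $K$. By (a), the function $z-v$ has no non-negative maximum on $\A\cap(Z_R\times[-R^3,0])$. So $z<v$ on this set.

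\emph{Step 2: a stationary limit.} Suppose that the lemma fails along sequences $R\to\infty$ and $\nu'\to\nu$. By Step 1, the upper limit of the counterexamples is a subsolution on $\R^3\times(-\infty,0]$ that lies in $\{z\le f\}$ and meets $\partial B_1$ at time $0$. Take the closure of the union of its forward translates in time, restricted to $t\le0$. This is a subsolution whose slice $S$ at time $0$ contains all earlier slices. Thus $S$ is stationary, $S\subset\{z\le f\}$ and $S\cap\partial B_1\ne\emptyset$.

For outer obstacles and inclusions this contradicts Lemma \ref{lem:slide}. So let $K$ be an inner obstacle. The set $S$ is unbounded, since $|X|^2$ cannot have a maximum on $S$ outside $K$. Choose $\theta\in(1,2)$ with $\theta c(K,\nu)<a'$. We shall construct a holding set for $\theta K$ of growth at least $a'$, which is impossible.

\emph{Step 3: replacing $S$ by a minimal surface.} Let $\Ob$ be the open $\tau$-neighbourhood of $S\cup K$. We take $\tau$ so small that $\Ob\subset W:=\{z<f+1\}$ and that the closed $\tau$-neighbourhood of $K$ lies in $\theta K$. For large $T$ let $P$ be the horizontal lower half-space whose boundary meets $\partial W$ along $|x|=T$. Since $W\setminus P$ is bounded, there is a set $E$ which minimises perimeter, measured in a large ball, subject to
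\[\Ob\cup P\subset E\subset W\cup P.\]
Let $G$ differ from $E$ in a compact subset of $\{|x|<T\}$. For a ball $B$ of radius $\tau$, the isoperimetric inequality gives $\Per(G\cap B)\ge\frac3\tau|G\cap B|$, and therefore
\[\Per(G\cup B)\le\Per(G)+\Per(B)-\Per(G\cap B)\le\Per(G)+\tfrac3\tau|B\setminus G|.\]
As $\Ob$ is a countable union of such balls, the same estimate holds with $\Ob$ in place of $B$, compare \cite{BM}. Taking the union with the half-space $P$ does not increase perimeter. Neither does intersecting with $W\cup P$, which agrees with the mean convex subgraph $W$ in $\{|x|<T\}$. Hence
\begin{equation}\label{almost}
\Per(E)\le\Per(G)+\tfrac3\tau|\Ob\setminus G| .
\end{equation}
So $E$ is an almost minimiser in $\{|x|<T\}$. By \cite[Part III]{Mag}, its boundary there is a $C^{1,\alpha}$ surface of bounded mean curvature, hence of class $W^{2,p}$ for all $p<\infty$. By \eqref{almost}, $H\ge0$, and $H=0$ outside $\overline\Ob$.

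At almost every point the surface has a second order Taylor expansion. Suppose that $H>0$ at such a point $X\in\overline\Ob\setminus\theta K$. Then some $\ph$ with $\Delta_T\ph>0$ has a local maximum on $\overline E$ at $X$. Pick $X'\in S\setminus K$ with $|X-X'|\le\tau$. Since $S+(X-X')\subset\overline E$, a translate of $\ph$ has a local maximum on $S$ at $X'$. This contradicts stationarity. Thus $\partial E$ is a smooth minimal surface in $\{|x|<T\}\setminus\theta K$.

\emph{Step 4: the end.} Let $A(s)$ be the area of $\partial E\cap B_s$. Comparison with $W\cup P$ gives $A(T)\le\pi T^2+C\log T$, and \eqref{almost} gives $A(3)\le C$. As $\partial E$ is minimal outside $B_2$, the first variation formula yields $2A(s)\le sA'(s)+C$ for $3\le s\le T$. Hence
\[A(s)\le\big(\pi+CT^{-2}\log T\big)s^2+C .\]
Let $T\to\infty$. By compactness and regularity of almost minimisers, a subsequence converges, with boundaries converging locally in $C^1$, to a set $E_\infty$ with $\Ob\subset E_\infty\subset W$. Its boundary is minimal outside $\theta K$ and has area at most $\pi s^2+C$ in $B_s$. The boundary is unbounded, because $\Ob$ and $\R^3\setminus W$ are.

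Every blow-down of $\partial E_\infty$ is therefore a non-zero stationary integral cone of density at most one in $\{z\le0\}$. So it is the plane $\{z=0\}$ with multiplicity one. By Allard's theorem \cite{All}, outside a compact set $\partial E_\infty$ is the graph of a function $v_\infty$ with $Dv_\infty\to0$. Such an end is conformally a punctured disc over which the Gauss map extends. It thus has finite total curvature, and $v_\infty=-a_\infty\log|x|+O(1)$, see \cite{Sch}. From $E_\infty\subset W$ we see that $E_\infty$ lies below this graph and that $a_\infty\ge a'$. Then $\overline E_\infty\cup\theta K$ is the required holding set.
\end{proof}

\begin{lemma}[Holding]\label{lem:hold}
Let $0<a<c^-(-\nu)$. There are $a'\in(a,1)$ and a closed set $F$ with
\[\{z\ge a'\log(1+|x|)+C\}\subset F\subset\{z\ge a'\log(1+|x|)-C\}\]
such that the following holds for all $R\ge2$ and all rotations $Q$ close to the identity. Let $\A$ be a subsolution for the particle $QK$ near $Z_R\times[t_1,t_2]$. If $\A$ misses $F\cap Z_R$ at time $t_1$ and misses $F\cap\partial Z_R$ at all times, then it misses $F\cap Z_R$ at all times.
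\end{lemma}

\begin{proof}
If $K$ is an outer obstacle, take $\theta<1$ close to $1$ and a holding set $F$ for $(\theta K,-\nu)$ of growth $a'>a$. For $Q$ close to the identity, $\theta K\subset\interior QK$.

If $K$ is an inclusion, take $a'\in(a,\varrho\frac{1-\sigma}2)$ and $z_0=\sqrt{\varrho^2-a'\varrho}$, and put
\[F=\{z\ge z_0,\ |x|\le a'\cosh((z-h)/a')\}.\]
Here $h<z_0$ is chosen so that the catenoid passes through the circle $\partial K\cap\{z=z_0\}$. On this circle equality holds in \eqref{angle}, so $-N\cdot n=1-2a'/\varrho>\sigma$. The part of the solid catenoid just below $z_0$ lies in $\interior K$.

In both cases there is thus a continuous function $d\ge0$ on $Z_R\setminus\interior QK$ that vanishes exactly on $F$ and, where it is small and positive, is the distance to a smooth minimal surface. At such points $\Delta_Td=\Delta d\le0$. If such a point lies on an inclusion, then also $-\nabla d\cdot n>\sigma$.

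Suppose that $\A$ first meets $F\cap Z_R$ at time $t_*$. By Lemma \ref{lem:elem}(i), $d$ takes arbitrarily small positive values on $\A$ at times $t'<t_*$. On the other hand, $d$ has a positive lower bound at the points of $\A$ on the parabolic boundary. For small $\mu>0$ and suitable $t'$, the function $-d-\mu t$ therefore attains its maximum over $\A\cap(Z_R\times[t_1,t'])$ off the parabolic boundary, at a point where $d$ is small and positive. There (a), (b) and (c) all fail.
\end{proof}

\section{Estimates on the distribution of the particles}\label{sec:random}

A \emph{frame} is a pair $(Y,Q)$, where $Y\in\eps^2\mathbb Z^3$, $|Y|\le1/\eps$, and $Q$ belongs to a fixed $\eps$-net of $SO(3)$ with $O(\eps^{-3})$ elements. There are at most $C\eps^{-12}$ frames. From now on $(x,z)$ denotes the anisotropic coordinates of a frame,
\begin{equation}\label{coords}
X=Y+Q\big(\sqrt{\eps\Lambda}\,x,\ \eps\Lambda z\big).
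\end{equation}
In these coordinates the Poisson points $(x_i,z_i)$ of type $j$ have intensity $\lambda_j\Lambda$. For an integer $L$ put
\[D=[-2L,2L]^2\times[-L^3,L^3],\qquad\eta=L^{-2},\qquad N_j=\lambda_j\Lambda L^{-12},\]
and divide $D$ into cubical \emph{cells} of side $L^{-4}$.

\begin{lemma}\label{lem:random}
For $\delta\in(0,1)$ there are $C_\delta$ and $L_\delta$ such that for each $L\ge L_\delta$ the following holds almost surely, for all small $\eps$ and in every frame. One can divide the particles with centres in $D$ into \emph{regular} and \emph{irregular} ones, and add \emph{fictitious} points to $D$, each with a type, so that
\begin{enumerate}[(i)]
\item each cell contains between $(1-\delta)N_j$ and $(1+\delta)N_j$ regular or fictitious points of type $j$;
\item there are at most $C_\delta\Lambda$ irregular and fictitious points;
\item $\sum_{k\ne i}\log_+(2\eta/|x_i-x_k|)\le\delta^2\Lambda$ for each regular $i$;
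\item $\sum_k\log_+(\eta/|x_k|)\le20\Lambda$.
\end{enumerate}
The sums run over all particles with centres in $D$.
\end{lemma}

\begin{proof}
By the Borel--Cantelli lemma it suffices to show that the claim fails in a given frame with probability $O(\eps^{16})$. We work with the Poisson points before deletion and discard four events of that probability. Let $\lambda=\sum\lambda_j$.

\emph{Counts.} A Poisson variable $N$ with mean $m$ satisfies $\mathbb E\,e^{\pm\delta(N-m)}\le e^{\delta^2m}$, and hence $\mathbb E\exp\big(\delta(|N-m|-\delta m)_+\big)\le3$. Let $N_{\omega,j}$ be the number of points of type $j$ in the cell $\omega$. These variables are independent, and their number does not depend on $\eps$. By Markov's inequality we may assume
\begin{equation}\label{counts}
\sum_{\omega,j}\big(|N_{\omega,j}-N_j|-\delta N_j\big)_+\le17\Lambda/\delta .
\end{equation}

\emph{Crowded points.} Call a point in $D$ crowded if it violates the inequality in (iii), and let $m=\lceil20/\delta^2\rceil$. We have $\int_{|y|<s}(s/|y|-1)\,dy=\pi s^2$ and $\eta^2L^3=1/L$. By the Mecke formula and the exponential formula \cite{LP}, the expected number of $m$-tuples of crowded points with mutual horizontal distances larger than $4\eta$ is at most
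\[(C_L\Lambda)^m\,e^{-m\delta^2\Lambda}\,e^{8\pi m\lambda\Lambda/L}.\]
For large $L$ this is $O(\eps^{16})$. So we may assume that the crowded points lie in $m$ vertical columns of radius $4\eta$. The cells meeting these columns have total volume at most $Cm/L\le1$. By \eqref{counts}, there are at most $(2\lambda+17/\delta)\Lambda$ crowded points.

\emph{The origin.} The exponential of the sum in (iv) has expectation $e^{2\pi\lambda\Lambda/L}$. So we may assume (iv).

\emph{Deleted points.} Call two Poisson points a close pair if one lies in $D$ and their Euclidean distance is at most $2\eps^\beta$. The expected number of families of $m'$ disjoint close pairs is at most $(C_L\eps^{3\beta-2})^{m'}$, which is $O(\eps^{16})$ for a fixed large $m'$. So we may assume that a maximal disjoint family contains fewer than $2m'$ points. Any other deleted point in $D$ is within distance $\eps^\beta$ of a point of this family. By maximality, each point of the family has at most one such neighbour. Thus at most $4m'$ points of $D$ are deleted.

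Declare the crowded particles irregular. In each cell declare further particles irregular, or add fictitious points, until (i) holds. The estimates above give (ii).
\end{proof}

We fix a realisation for which the lemma holds for all rational $\delta$ and all $L\ge L_\delta$. The remaining arguments are deterministic.

\section{Construction of the barriers}\label{sec:barrier}

\begin{proposition}\label{prop:main}
Let $\A^\eps$ be subsolutions, and let $\ph$ be smooth with $\nabla\ph(X_0,t_0)\ne0$. Suppose that along a subsequence there are points $(Y_\eps,t_\eps)\in\hA^\eps$ converging to $(X_0,t_0)$ such that
\[\ph\le\ph(Y_\eps,t_\eps)\quad\text{on }\hA^\eps\cap\big(U\times[t_\eps-\tau_\eps,t_\eps]\big),\]
where $U$ is a fixed ball about $X_0$, $\tau_\eps\le t_\eps$ and $\tau_\eps/(\eps\Lambda)\to\infty$. Then $V\ge\Phi(\nu,H)$, where $\nu$, $V$ and $H$ are the values of $\nabla\ph/|\nabla\ph|$, $\ph_t/|\nabla\ph|$ and $\Delta_T\ph/|\nabla\ph|$ at $(X_0,t_0)$.
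\end{proposition}

\begin{proof}
Assume that $V<\Phi(\nu,H)$.

\emph{Step 1: rescaling.} Choose frames $(Y,Q_\eps)$ with $|Y-Y_\eps|\le C\eps^2$ and with $Q_\eps e_3$ within $C\eps$ of the direction of $\nabla\ph(Y_\eps,t_\eps)$. We may assume that $Q_\eps$ converges. We use the coordinates \eqref{coords} and write the time as $t_\eps+\eps\Lambda t$. We shrink $U$ so that $\nabla\ph\cdot\nu>0$ on $\overline U$ at time $t_0$, consider only points in $U$, and drop the index $\eps$ on $\A$.

By Taylor's theorem there is a symmetric $2\times2$ matrix $M$ of trace $H$ such that, for any fixed $L$ and small $\eps$,
\begin{equation}\label{below}
z\le q(x,t)+1\quad\text{on }\hA\cap\{|x|\le2L,\ -2L^2\le t\le0\},
\end{equation}
where $q=-\frac12x\cdot Mx-Vt$. Choose $\mu>0$ so small that $V'=V+\mu$ and $H'=H-4\mu$ satisfy $V'\ne0$ and $V'<\Phi(\nu,H')$. Put
\[g=q+\mu\big(|x|^2-t-\tfrac12L^2\big).\]
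If $V'>0$ we speak of the \emph{receding} case and set $\kappa=\kappa_+(\nu)$. If $V'<0$ we speak of the \emph{advancing} case and set $\kappa=-\kappa_-(-\nu)$. In both cases \eqref{law} gives
\begin{equation}\label{gap}
g_t-\Delta g=H'-V'>\kappa .
\end{equation}

Let $\gamma=(1-\beta)/2$. We choose first a small rational $\delta<\gamma/20$, then a large $L$, and finally let $\eps\to0$. Constants $C$ are independent of all three, $C_\delta$ may depend on $\delta$, and $C_L$ on $\delta$ and $L$. The symbol $o(1)$ refers to $\eps\to0$. Put
\[p=\tfrac12-\delta^2,\qquad r=\eps^{p},\qquad\bar r=\eps^{1/2-\gamma},\qquad R=\eps^{-\gamma}\sqrt\Lambda .\]
In the new coordinates, $B_\eps(X_i)$ has horizontal radius $\sqrt{\eps/\Lambda}<r$ and vertical radius $1/\Lambda$. The cylinder $\mathcal Z_i=X_i+\eps Q_\eps Z_R$ lies over the disc $|x-x_i|\le\bar r$. It meets no other ball $B_\eps(X_k)$, since $\eps R\ll\eps^\beta$. The Euclidean height of $D$ is much smaller than $\eps^\beta$, so distinct particles in $D$ satisfy
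\begin{equation}\label{sep}
|x_i-x_k|\ge\eps^{-\gamma/2}\,\bar r .
\end{equation}

\emph{Step 2: the amplitudes.} We define functions $\alpha^j\colon\R\to[-1,2]$.

In the receding case let $a_j=c_j^+(\nu)+\delta$. Let $\alpha^j$ be the continuous function which vanishes outside $[-\delta,pa_j+2\delta]$, equals $a_j$ on $[pa_j-\delta,pa_j+\delta]$, and is affine on the two remaining intervals.

In the advancing case let $a_j=(c_j^-(-\nu)-\delta)_+$ and
\[\alpha^j(\zeta)=\frac{\zeta+4\delta^2}p\quad\text{for }-4\delta^2-pa_j\le\zeta<4\delta^2,\qquad\alpha^j(\zeta)=0\quad\text{otherwise}.\]

In both cases $|(\alpha^j)'|\le C/\delta$ away from the jumps, the total variation of $\alpha^j$ is at most $C$, and
\begin{gather}
2\pi\sum_j\lambda_j\int_\R\alpha^j=\kappa+O(\delta),\label{mass}\\
|p\,\alpha^j(\zeta)-\zeta|\ge4\delta^2\quad\text{unless}\quad\alpha^j(\zeta)=c_j^+(\nu)+\delta.\label{miss}
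\end{gather}

\emph{Step 3: the barrier.} Let $\psi\ge0$ be a smooth radial function with integral one supported in the unit disc. Put $\psi_s=s^{-2}\psi(\cdot/s)$, $\Gamma_s=-\psi_s*\log|\cdot|$ and $G=\Gamma_r-\Gamma_\eta$. Then $-\Delta\Gamma_s=2\pi\psi_s$, and $-s\,\partial_s\Gamma_s(x)$ is the mass of $\psi$ outside the disc of radius $|x|/s$. Hence
\begin{equation}\label{G}
0\le G(x)\le\log_+\frac{\eta}{\max(r,|x|)}\le G(x)+C .
\end{equation}
In particular, $G/\Lambda=p+o(1)$ for $|x|\le r$, and $G/\Lambda=p-(\gamma-\delta^2)+o(1)$ for $|x|=\bar r$.

Apply Lemma \ref{lem:random} and define
\[b(x)=\frac2\Lambda\sum_{i\text{ irregular or fictitious}}\big(\Gamma_\eta(x-x_i)+\log8L\big).\]
By part (ii) of that lemma, $0\le b\le C_\delta\log L$ and $|Db|\le C_\delta L^2$ on $[-2L,2L]^2$. For regular and fictitious points put
\[\zeta_i(t)=z_i-g(x_i,t)-b(x_i),\qquad\alpha_i(t)=\alpha^{j(i)}(\zeta_i(t)),\]
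and for irregular particles put $\alpha_i\equiv2$. In the following, unmarked sums run over the particles with centres in $D$, of which there are at most $C_L\Lambda$. With $y_i=\log(1+|x-x_i|^2/r^2)$, the barrier is
\[h=g+b+\frac1\Lambda\sum_i\alpha_i(t)\,G(x-x_i)-\frac1{\Lambda^4}\sum_i(y_i^2+y_i),\qquad|x|\le L,\ -L^2\le t\le0 .\]
The last term is $o(1)$. Since $\zeta_i'=V'$, each $\alpha_i$ is piecewise affine and left-continuous, and its jumps are upwards. So $h$ is lower semicontinuous, and it is smooth on a short interval $(t',t]$ before each time $t$. By $h_t$ we mean the left derivative.

If $i$ is regular and $|x-x_i|\le|x-x_k|$, then $G(x-x_k)\le\log_+(2\eta/|x_i-x_k|)$. Lemma \ref{lem:random}(iii) therefore has two consequences. First, if $i$ is the regular particle nearest to $x$, then
\begin{equation}\label{near}
\sum_{k\ne i\text{ regular}}G(x-x_k)\le\delta^2\Lambda,\qquad\text{and hence}\qquad h\ge g-1 .
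\end{equation}
Secondly, by \eqref{sep}, for regular $i$ and $|x-x_i|\le\bar r$,
\begin{equation}\label{local}
\big|h-z_i+\zeta_i-\alpha_iG(x-x_i)/\Lambda\big|\le2\delta^2+o(1).
\end{equation}
For every particle $i$, regular or not, \eqref{sep} also shows that at each time
\begin{equation}\label{osc}
h-\alpha_iG(x-x_i)/\Lambda\quad\text{has oscillation }o(1)\text{ on }|x-x_i|\le\bar r .
\end{equation}
Finally, Lemma \ref{lem:random}(iv) gives, for large $L$,
\begin{equation}\label{centre}
h(0,0)\le-\tfrac12\mu L^2+C_\delta\log L+40<-1 .
\end{equation}

\emph{Step 4: the differential inequality.} In the new coordinates the operator $\M$ becomes an operator $\M_\eps$ with $|\M_\eps h-\Delta h|\le\eps\Lambda|Dh|^2|D^2h|$. We claim that
\begin{equation}\label{super}
h_t>\M_\eps h,\quad\text{unless }|x-x_i|\le r\text{ and }\alpha_i(t)<0\text{ for some }i.
\end{equation}
Let $\Sigma(x)=\sum_i(r^2+|x-x_i|^2)^{-1}$. A direct computation gives $\Delta\sum_i(y_i^2+y_i)\ge4\Sigma$. At the points in question, all terms $\alpha_i\psi_r(x-x_i)$ are non-negative. The term $-\Delta b$ cancels the contribution of $\psi_\eta$ from the irregular particles, and for fictitious points we use $2\ge-\alpha_i$. Thus
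\begin{align*}
h_t-\Delta h\ge H'-V'&-\frac{2\pi}\Lambda\sum_{i\text{ regular or fictitious}}\alpha_i\,\psi_\eta(x-x_i)\\
&-\frac C{\delta\Lambda}\sum_{i\text{ regular}}G(x-x_i)+\frac{4\Sigma}{\Lambda^4}.
\end{align*}
By Lemma \ref{lem:random}(i), the first sum is, up to an error $O(\delta)$, a Riemann sum for
\[2\pi\sum_j\lambda_j\iint\alpha^j\big(z-g(y,t)-b(y)\big)\,\psi_\eta(x-y)\,dz\,dy=2\pi\sum_j\lambda_j\int_\R\alpha^j .\]
The integrand is supported in $D$, since $|g+b|\le C_\delta L^2$. Within a cell, the argument of $\alpha^j$ varies by at most $C_\delta L^{-2}$, and $\psi_\eta$ varies by at most $C\eta^{-2}L^{-2}$. As $\alpha^j$ has bounded variation, the discretisation error is at most $C_\delta L^{-2}\le\delta$. By \eqref{mass}, the first sum, with its prefactor, equals $\kappa+O(\delta)$.

By \eqref{near}, the second sum contributes at most $C\delta+CG(x-x_i)/(\delta\Lambda)$, where $i$ is the nearest regular particle. The latter term is $o(1)$ if $|x-x_i|\ge\Lambda^{-3}$. Otherwise it is at most $C/\delta\le\Lambda^{-4}\Sigma$.

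Lastly, $|Dh|\le C_L/r$ and $|D^2h|\le C_L(1+\Sigma)$, so
\[|\M_\eps h-\Delta h|\le C_L\Lambda\,\eps^{2\delta^2}(1+\Sigma)\le o(1)+\Lambda^{-4}\Sigma .\]
Altogether $h_t-\M_\eps h\ge H'-V'-\kappa-C\delta-o(1)$. For small $\delta$, \eqref{gap} gives \eqref{super}.

\emph{Step 5: the first contact.} Consider the points of $\hA$ with $|x|\le L$, $-L^2\le t\le0$ and $z\ge h(x,t)$. They form a compact set. It contains $(Y_\eps,t_\eps)$ by \eqref{centre}, because this point has coordinates $x=O(\eps^{3/2})$, $z=O(\eps)$, $t=0$, and $|Dh|\le C_L/r$. On this set, \eqref{below} and \eqref{near} give $g-1\le q+1$, so $|x|^2-t\le\frac34L^2$ for large $L$.

Let $(x_*,z_*,t_*)$ be a point of the set with the least time, and let $X_*$ be its position. By Lemma \ref{lem:elem}(ii) and the left-continuity of $h$,
\begin{equation}\label{under}
z\le h\quad\text{on }\hA\cap\{|x|<L,\ -L^2\le t\le t_*\},\qquad z_*=h(x_*,t_*).
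\end{equation}
We rule out three cases.

\emph{Case 1: $X_*\in\partial B_\eps(X_i)$ for some $i$.} Then $X_i$ lies in $D$ and $h(x_*,t_*)=z_i+o(1)$. We have $\alpha_i(t_*)\ge c^+_{j(i)}(\nu)+\delta$. For regular $i$ this follows from \eqref{local} and \eqref{miss}, and for irregular $i$ it holds because $\alpha_i=2$. By \eqref{osc} and \eqref{G}, at time $t_*$,
\begin{align*}
h&\le z_i+o(1)&&\text{for }|x-x_i|\le\bar r,\\
h&\le z_i-(\gamma-\delta^2)\,\alpha_i(t_*)+o(1)&&\text{for }|x-x_i|=\bar r .
\end{align*}
An interval of original length $\eps^2R^3$ has length $\eps^{1-3\gamma}\sqrt\Lambda$ in the variable $t$, and $3\gamma<1$. The $\alpha_k$ have slopes at most $C/\delta$ in absolute value and jump only upwards. So both bounds hold on such an interval ending at $t_*$.

Now rescale the particle to unit size. The height becomes $\Lambda(z-z_i)$, and $\log R=(\gamma+o(1))\Lambda$. Since $2\delta^2/\gamma<\delta/2$, \eqref{under} shows that the hypotheses of Lemma \ref{lem:release} hold in $\mathcal Z_i$ with $a=c^+_{j(i)}(\nu)+\delta/2$. Hence $\A_{t_*}$ misses $\partial B_\eps(X_i)$, a contradiction.

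\emph{Case 2: $|x_*-x_i|\le r$ and $\alpha_i(t_*)<0$ for some $i$.} Then we are in the advancing case, $i$ is regular, and $a_j>0$ for $j=j(i)$. Apply Lemma \ref{lem:hold} with $a=a_j+\delta/2$ to $K_j$, viewed in the limit of the frames, and put $F_i=X_i+\eps Q_\eps F$. In the new coordinates, $F_i\subset\{z\ge z_i-o(1)\}$, and
\begin{align*}
F_i&\supset\{z\ge z_i+a'\delta^2+o(1)\}&&\text{over }|x-x_i|\le r,\\
F_i&\subset\{z\ge z_i+a'\gamma-o(1)\}&&\text{over }|x-x_i|=\bar r .
\end{align*}
For $-L^2\le t\le t_*$ we have $\zeta_i\ge-4\delta^2-pa_j$, hence $p\alpha_i-\zeta_i\le4\delta^2$ and $\alpha_i\ge-a_j$. For $|x-x_i|=\bar r$, \eqref{local} and $\delta<\gamma/20$ then give
\[h\le z_i+a_j\gamma+7\delta^2\le z_i+a'\gamma-3\delta^2 .\]
By \eqref{under}, $\A$ misses $F_i$ on the lateral boundary of $\mathcal Z_i$. It misses the top of $\mathcal Z_i$ by \eqref{below}, and $F_i$ misses the bottom.

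At the initial time,
\[z_i\ge g(x_i,-L^2)-1\ge q(x_i,-L^2)+\tfrac12\mu L^2-1 .\]
By \eqref{below}, $\hA$ misses both $F_i\cap\mathcal Z_i$ and $\partial B_\eps(X_i)$ for $-L^2-1\le t\le-L^2$. By Lemma \ref{lem:elem}(iii), $\A$ misses $F_i\cap\mathcal Z_i$ at time $-L^2$. Lemma \ref{lem:hold} now shows that $X_*\notin F_i$. But $p\alpha_i-\zeta_i=4\delta^2$ at time $t_*$, so \eqref{local} gives $z_*\ge z_i+2\delta^2-o(1)$. As $a'<1$, this means $X_*\in F_i$, a contradiction.

\emph{Case 3: neither of the above.} Then $\A=\hA$ near $X_*$, and $X_*$ lies outside all particles. Extend $h$ smoothly beyond $t_*$. By \eqref{under}, $z-h$ touches $\A$ at $(X_*,t_*)$. Now (a) contradicts \eqref{super}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\A^*$ be the upper limit of the sets $\hA^\eps$. We show that its indicator function is a viscosity subsolution of \eqref{limit}. Let $\ph$ have a local maximum on $\A^*$ at $(X_0,t_0)$ with $t_0>0$. We may assume that the maximum is strict. If $\nabla\ph\ne0$ there, then along a subsequence $\ph$ has local maxima on $\hA^\eps$ that converge to $(X_0,t_0)$. Proposition \ref{prop:main} gives the required inequality
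\begin{equation}\label{visc}
\ph_t\ge|\nabla\ph|\,\Phi\Big(\frac{\nabla\ph}{|\nabla\ph|},\frac{\Delta_T\ph}{|\nabla\ph|}\Big).
\end{equation}

For critical points and for the initial time we use shrinking balls. Suppose that $\hA^\eps_s\cap\overline B_{2\rho}(X)=\emptyset$ for all small $\eps$. We claim that for small $\eps$ the set $\hA^\eps$ misses
\[\big\{(Y,t)\colon|Y-X|^2+5(t-s)\le\rho^2,\ s\le t\le s+\rho^2/10\big\}.\]
Otherwise, by Lemma \ref{lem:elem}(ii) and (iv), the first contact occurs on the lateral boundary at a time $t_\eps\ge s+c\,\eps^\beta$. Proposition \ref{prop:main} then applies to $-|Y-X|^2-5t$. For this function $V<H<0$, while $\Phi(\nu,H)\ge H$ for $H<0$. This proves the claim.

It follows that $\A_0^*\subset\{u_0\ge0\}$. It also follows that for $(X,t)\in\A^*$ with $t>0$ and small $\rho$, the set $\A^*$ has a point within distance $2\rho$ of $X$ at time $t-\rho^2/20$. Hence $\ph_t\ge0$ at each local maximum on $\A^*$ where $\nabla\ph=0$ and $D^2\ph=0$.

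If only $\nabla\ph(X_0,t_0)=0$, we argue as G.~Barles and C.~Georgelin \cite{BG}. Maximise $\ph(Y,t)-k|X-Y|^4$ locally over $(X,t)\in\A^*$ and $Y\in\R^3$. The maximum points $(X^k,Y^k,t^k)$ converge to $(X_0,X_0,t_0)$. If $X^k\ne Y^k$, then $\nabla\ph(Y^k,t^k)\ne0$, and \eqref{visc} for a translate of $\ph$ gives $\ph_t\ge\Delta_T\ph-C|\nabla\ph|$ at $(Y^k,t^k)$. If $X^k=Y^k$, then $D^2\ph\le0$ there, and the previous paragraph gives $\ph_t\ge0$. In the limit, $\ph_t\ge\Delta_T\ph$ at $(X_0,t_0)$. This is the subsolution inequality at a critical point.

As the equation is geometric, $\min\{1,(1+u)_+\}$ is a solution. At time zero it dominates the indicator function of $\A^*$. The comparison principle gives $\A^*\subset\{u\ge0\}$, which is the assertion about $\hA^\eps$.

For the dual medium, $\kappa_+$ and $\kappa_-$ are exchanged. This replaces $\Phi(\nu,H)$ by $-\Phi(-\nu,-H)$, and $-u$ solves the corresponding equation. So the assertion about $\hB^\eps$ follows as well. The $L^1$ convergence holds because the balls $B_\eps(X_i)$ fill a volume fraction $O(\eps^{3-3\beta})$.
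\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that $\hA^\eps$ meets $\R^3\setminus\Omega$ along a subsequence. Either $\Omega$ or its complement is bounded. By Lemma \ref{lem:elem}(ii) and (iv) there is thus a first such time $t_\eps$, the contact occurs at a point $Y_\eps\in\partial\Omega$, and $\hA^\eps_t\subset\overline\Omega$ for $t\le t_\eps$. We may assume $Y_\eps\to X_0$. By Lemma \ref{lem:elem}(iv), $\hA^\eps$ misses a small ball $U$ about $X_0$ during $[0,c\,\eps^\beta]$ for some $c>0$.

We repeat the proof of Proposition \ref{prop:main} with the signed distance to $\partial\Omega$ as $\ph$. Now $q$ is independent of time, and \eqref{below} holds at all times up to $t_\eps$. Take $g=q+\mu(|x|^2-\frac12L^2)$, $V'=0$ and the amplitudes of the advancing case. For small $\mu$, \eqref{gap} holds by the assumption on $H$. The barrier $h$ is then independent of time, so Steps 3 and 4 are valid for all times.

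In Step 5 we use the interval of original times $[\frac12c\,\eps^\beta,t_\eps]$. The first contact satisfies $|x_*|^2\le\frac34L^2$ and occurs after time $c\,\eps^\beta$. This leaves enough earlier time for Case 1. In Case 2 the initial condition of Lemma \ref{lem:hold} follows from Lemma \ref{lem:elem}(iii), as $\hA^\eps$ misses $U$ during $[0,c\,\eps^\beta]$. The rest of the argument is unchanged and gives a contradiction. The statement about $\hB^\eps$ is the same statement for the dual medium.
\end{proof}

\section{Interpretation: back to Zener's problem}

Consider one type of spherical particle, of radius $r_0=\varrho\,\eps$. We include inner and outer obstacles as the cases $\sigma=1$ and $\sigma=-1$, which Corollary \ref{cor:c} allows. The particles fill the volume fraction $f=(1+o(1))\frac{4\pi}3\lambda\varrho^3\eps/\Lambda$, so $\log(1/f)=(1+o(1))\Lambda$. Formula \eqref{kappa} becomes
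\[\kappa_\pm=\frac\pi8\lambda\varrho^2(1\pm\sigma)^2=(1+o(1))\,\frac3{32}\,(1\pm\sigma)^2\,\frac{f\log(1/f)}{r_0}.\]
An inner obstacle thus resists a receding surface and has no effect on an advancing one.

Grain boundaries correspond to $\sigma=0$. Then $\kappa_+=\kappa_-=:\kappa$, and \eqref{law} is the familiar rule $V=\operatorname{sign}(H)\,(|H|-\kappa)_+$. The pressure $\kappa$ exceeds Zener's order of magnitude $f/r_0$ by a logarithmic factor, as predicted in \cite{HH}.

In particular there is a critical grain radius
\[R_*=\frac2\kappa=(1+o(1))\,\frac{64}3\,\frac{r_0}{f\log(1/f)} .\]
By Theorem \ref{thm1}, a round grain of smaller radius follows $\dot R=-2/R+\kappa$ in the limit and disappears in finite time. For a round grain of larger radius, Theorem \ref{thm2} applies to a slightly larger ball and, in its dual form, to the exterior of a slightly smaller one. For small $\eps$, the boundary of such a grain therefore stays for all time in any prescribed neighbourhood of its initial position.

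\end{document}
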